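\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm, geometry, enumerate}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\let\le\leqslant
\let\ge\geqslant
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\eps{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\re}{Re}

\title{Ballistic cluster--cluster aggregation is fractal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
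In ballistic cluster--cluster aggregation, rigid and randomly oriented clusters of hard spheres collide along random straight lines and stick at first contact. We prove that the aggregates are fractal in every dimension $d\ge2$. The mean number of particles within distance $r$ of a particle is $O(r^{d-\eps})$, uniformly in the size of the aggregate, and with high probability an aggregate of $N$ particles has radius between $N^{1/d+\eps}$ and $N^{1-\eps}$. This holds for both the hierarchical and the polydisperse model. The proof applies to any sticking rule under which the relative position of the two clusters is sufficiently spread out, and so it also covers Brownian collisions in all dimensions $d\ge 2$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Cluster--cluster aggregation}

\subsubsection*{Description of a collision}
Cluster--cluster aggregation describes the formation of flocs, soot and dust grains by irreversible collisions between rigid clusters. The version with straight trajectories goes back to Sutherland \cite{Sutherland}. The version with diffusive trajectories is due to Meakin \cite{Meakin83} and to Kolb, Botet and Jullien \cite{KBJ}.

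Fix $d\ge2$. For a finite set $A\subset\R^d$, let $\bar A$ be the union of the closed balls of diameter one centred at the points of $A$. We call a non-empty $A$ a \emph{cluster} if its points are at mutual distances at least one and $\bar A$ is connected. For two clusters $A,B$ let
\[
U(A,B)=\bar A-\bar B=\{x\in\R^d:\dist(x,A-B)\le1\}.
\]
If $x\in\partial U(A,B)$, then $A$ and $B+x$ touch without overlapping. A \emph{sticking rule} assigns to each pair of clusters, in a measurable way, the law of a pair $(O,x)\in SO(d)\times\R^d$ with $x\in\partial U(A,OB)$. The outcome of the collision is the cluster
\[
A\oplus B=A\cup B^*,\qquad B^*=OB+x .
\]

In the \emph{ballistic rule}, $O$ is uniform on $SO(d)$ and $\theta$ is an independent uniform unit vector. The impact parameter $b$ is then chosen uniformly in the orthogonal projection of $U(A,OB)$ onto $\theta^\perp$, and $x$ is the first point of $U(A,OB)$ on the oriented line $b+\R\theta$. In the \emph{Brownian rule}, $O$ is again uniform, and $x$ is sampled from the harmonic measure of $U(A,OB)$ seen from infinity.

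\subsubsection*{Description of the growth process}
We treat two standard ways of iterating collisions. Both start from $X_0=\{0\}$.

In the \emph{hierarchical model} \cite{BJK}, time $t$ is a non-negative integer and $X_{t+1}=X_t\oplus X_t'$, where $X_t'$ is an independent copy of $X_t$.

In the \emph{polydisperse model}, one keeps a large pool of clusters and repeatedly merges two of them chosen uniformly at random. In the limit of an infinite pool, a typical cluster $X_t$, $t\in[0,\infty)$, is described as follows. Take a rate one Yule tree of height $t$, put a single particle at each leaf, and perform an independent collision at each branch point. We take this description as the definition.

We write $m_t=\E|X_t|$ for the mean mass. In the hierarchical model $|X_t|=m_t=2^t$. In the polydisperse model $|X_t|$ is geometric with mean $m_t=e^t$.

\subsection{Fractal aggregates}

\subsubsection*{Earlier work}
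The radius of gyration of a cluster is defined by
\[
R_g(A)^2=\frac1{2|A|^2}\sum_{y,z\in A}|y-z|^2 .
\]
Since the particles do not overlap and the cluster is connected, a cluster of $N\ge2$ particles satisfies $cN^{1/d}\le R_g\le N$. Simulations indicate that $R_g\approx N^{1/D}$ for an exponent $D$, the fractal dimension, which lies strictly between $1$ and $d$. For the ballistic rule one finds $D\approx1.55$ in the plane and $D\approx1.9$ in space, and the Brownian values are somewhat smaller; see \cite{Jullien,Meakin84,JB}. In high dimensions the clusters are expected to be transparent to each other, which leads to the prediction $D=\log4/\log(3/2)$ for the hierarchical model \cite{BW}. We know of no published improvement of either trivial bound for the ballistic model.

Most rigorous work on such exponents concerns particle--cluster aggregation, in which particles arrive one at a time. For diffusion-limited aggregation, Kesten \cite{Kesten} proved an upper bound on the radius, and Dembo and Junge \cite{DJ} recently excluded limit shapes of full density. Whether that model is fractal remains open. For ballistic particle--cluster aggregation on $\mathbb Z^2$, Bosch and Winter \cite{BoschWinter} proved that the dimension equals $2$. Random straight trajectories are therefore not enough to produce a fractal.

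\subsubsection*{The ballistic model}
Our main result is that the cluster--cluster model is fractal. Write
\[
\Pi_r(A)=\#\{(y,z)\in A\times A:|y-z|\le r\},
\]
so that $\E\Pi_r(X_t)/m_t$ is the mean number of particles within distance $r$ of a typical particle.

\begin{theorem}\label{T:main}
For every $d\ge2$ there are $\eps>0$ and $C<\infty$ such that the following holds for the ballistic rule, in both the hierarchical and the polydisperse model, and for all $t$.
\begin{enumerate}[(i)]
\item For all $r\ge1$ we have $\E\Pi_r(X_t)\le C\,m_t\,r^{d-\eps}$.
\item With probability at least $1-Cm_t^{-\eps}$,
\[
|X_t|^{1/d+\eps}\le R_g(X_t)\le\diam X_t\le|X_t|^{1-\eps}.
\]
\end{enumerate}
\end{theorem}

In particular, the filling factor $|X_t|/R_g(X_t)^d$ decays like a power of the mass. The constant $\eps$ given by the proof is very small, and we do not prove that the exponent $D$ exists.

\subsubsection*{General sticking rules}
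Little about straight trajectories is used in the proof. Define the effective radius $\ell(A)$ of a cluster by
\begin{equation}\label{eq:ell}
\ell(A)^{1-d}=\frac1{|A|^2}\sum_{y,z\in A}\big(1\vee|y-z|\big)^{1-d}.
\end{equation}

\begin{definition}\label{D:spread}
A sticking rule is \emph{spread} if there are $\Lambda\ge1$ and $\alpha\in(0,1/2]$ such that, for all clusters $A$ and $B$,
\begin{enumerate}[(a)]
\item the law of $O$ has density at most $\Lambda$ with respect to Haar probability measure;
\item almost surely, for all $z\in\R^d$ and $u>0$,
\[
\P\big(|x-z|\le u\bigm|O\big)\le\Lambda\Big(\frac{u}{\ell(A)\vee\ell(B)}\Big)^{\alpha}.
\]
\end{enumerate}
\end{definition}

\begin{theorem}\label{T:spread}
The conclusions of Theorem~\ref{T:main} hold for every spread rule, with $\eps$ and $C$ depending only on $d$, $\Lambda$ and $\alpha$.
\end{theorem}

\begin{proposition}\label{P:examples}
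The ballistic rule and the Brownian rule are spread in every dimension $d\ge2$.
\end{proposition}

Theorem~\ref{T:main} follows from these two statements.

\begin{remark}
Some hypothesis on the rule is necessary. In the hierarchical model, a rule that may choose $O$ and $x$ freely can build a box in $\mathbb Z^d$ by doubling its sides in turn.
\end{remark}

\subsection{Freezing of the structure factor}
It is plausible that every collision leaves voids comparable in size with the two clusters. The difficulty is to show that later collisions do not fill them in. The clusters are porous, so that they could in principle interpenetrate, and we have no a priori information on their shapes.

We work with the structure factor, that is, the mean squared Fourier transform of the cluster. A collision changes it by an interference term. We show that this term is small, \emph{relative to the structure factor itself}, at wavelengths much shorter than the clusters. The structure factor at a given wavelength is thus frozen once the clusters have outgrown that wavelength. Together with the hard-core constraint, this limits interpenetration. A second inequality, valid for non-negative densities with little overlap, shows that the fluctuations created at a given scale cannot all be cancelled before they freeze. It follows that the mean density around a particle drops by a constant factor on a positive proportion of scales.

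The estimate on the interference term uses the method of spherical averages, developed by Mattila \cite{Mattila84,Mattila87} for intersections of rotated sets and for distance sets. The projection bound in Section~\ref{SS:examples} is the energy argument familiar from Kaufman's proof of Marstrand's theorem; see \cite{MattilaBook}. Lemma~\ref{L:second} is a finite-difference relative of Glaeser's inequality for non-negative functions.

\subsection{Organization of the paper}
Section~\ref{S:prelim} introduces the structure factor and the associated densities. In Section~\ref{S:density} we prove part (i) of Theorem~\ref{T:spread}. Section~\ref{S:geometry} contains the upper bound on the diameter, the proof of part (ii), and the proof of Proposition~\ref{P:examples}. In Section~\ref{S:problems} we describe some questions that our results do not settle.

\section{Preliminaries}\label{S:prelim}

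Until Section~\ref{SS:examples} we fix a spread rule. Constants $c,C,C_1,\dots$ are positive and depend only on $d,\Lambda,\alpha$, unless indicated otherwise.

\subsection{Time and mass}
The two models can be handled together. Let $\tau$ be counting measure on the non-negative integers in the hierarchical model, and twice Lebesgue measure on $[0,\infty)$ in the polydisperse model. For $b>0$, $M\ge2$ and any time $u$,
\begin{equation}\label{eq:tau}
\int_{[u,\infty)}\Big(\frac{m_u}{m_t}\Big)^b\tau(dt)\le C_b,
\qquad
\tau\{t\ge u:m_t\le Mm_u\}\le C\log M .
\end{equation}
In both models the mass satisfies
\begin{equation}\label{eq:mass}
\E|X_t|^2\le2m_t^2,\qquad\P(|X_t|\le\lambda m_t)\le\lambda\quad(0<\lambda<1).
\end{equation}

\begin{lemma}\label{L:evolution}
Let $\Phi$ be a measurable function of clusters with $|\Phi(A)|\le C_\Phi|A|^2$. For $u\le t$,
\[
\frac{\E\Phi(X_t)}{m_t}-\frac{\E\Phi(X_u)}{m_u}
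=\int_{[u,t)}\frac{\E[\Phi(A\oplus B)-\Phi(A)-\Phi(B)]}{2m_v}\,\tau(dv),
\]
where in the integrand $A$ and $B$ are independent copies of $X_v$.
\end{lemma}

\begin{proof}
In the hierarchical model this is immediate from $m_{v+1}=2m_v$. In the polydisperse model, conditioning on the first branch point of the Yule tree gives
\[
\E\Phi(X_t)=e^{-t}\Phi(X_0)+\int_0^te^{-(t-v)}\,\E\Phi(X_v\oplus X'_v)\,dv .
\]
Hence $e^{-t}\E\Phi(X_t)$ has derivative $e^{-t}\big(\E\Phi(X_t\oplus X_t')-2\E\Phi(X_t)\big)$.
\end{proof}

\subsection{The structure factor}
Write $\hat A(\xi)=\sum_{y\in A}e^{-i\xi\cdot y}$, and let $\oint d\theta$ denote the average over the unit sphere. For $q>0$ define the structure factor and the interference term by
\[
S_t(q)=\frac1{m_t}\E\oint|\hat X_t(q\theta)|^2d\theta,
\qquad
J_t(q)=\frac1{m_t}\E\,\re\oint\hat A(q\theta)\overline{\widehat{B^*}(q\theta)}\,d\theta .
\]
Here, and whenever a collision at time $t$ is considered, $A$ and $B$ are independent copies of $X_t$. We have $|J_t|\le S_t\le2m_t$. Spherical averages of $|\hat B|^2$ are invariant under rigid motions of $B$, so Lemma~\ref{L:evolution} gives
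\begin{equation}\label{eq:S}
S_t(q)=S_u(q)+\int_{[u,t)}J_v(q)\,\tau(dv).
\end{equation}

Let $p_r(y)=(4\pi r^2)^{-d/2}e^{-|y|^2/4r^2}$, whose Fourier transform is $e^{-r^2|\xi|^2}$. Let $\omega(dq)$ be the image of $(2\pi)^{-d}d\xi$ under $\xi\mapsto|\xi|$. The \emph{density} and the \emph{overlap} at scale $r$ are
\begin{align*}
\rho_t(r)&=\frac1{m_t}\E\sum_{y,z\in X_t}p_r(y-z)=\int e^{-r^2q^2}S_t\,d\omega,\\
o_t(r)&=\frac1{m_t}\E\sum_{y\in A,\,z\in B^*}p_r(y-z)=\int e^{-r^2q^2}J_t\,d\omega .
\end{align*}
The following lemma collects their elementary properties.

\begin{lemma}\label{L:basic}
There is $r_0=r_0(d)\in(0,1]$ such that the following holds.
\begin{enumerate}[(i)]
\item $o_t(r)\ge0$ and $\rho_t(r)=\rho_u(r)+\int_{[u,t)}o_v(r)\,\tau(dv)$. In particular, $\rho_t(r)$ is non-decreasing in $t$.
\item $\rho_t(r)$ is a continuous, decreasing and convex function of $r^2$, and $\rho_t(r/2)\le2^d\rho_t(r)$.
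\item $(4\pi r^2)^{-d/2}\le\rho_t(r)\le2m_t(4\pi r^2)^{-d/2}$ and $\E\Pi_r(X_t)\le Cm_tr^d\rho_t(r)$.
\item $\rho_t(r_0)\le C$ and $2o_t(r_0)\le o_t(2r_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{eq:S}. Part (ii) follows from $S_t\ge0$ and $p_{r/2}\le2^dp_r$. For (iii), the lower bound comes from the diagonal terms and the upper bound from \eqref{eq:mass}; the last inequality holds because $p_r\ge cr^{-d}$ on the ball of radius $r$. For (iv), choose $r_0$ so small that
\[
p_{r_0}(y)/p_{2r_0}(y)=2^de^{-3|y|^2/16r_0^2}\le\tfrac12\quad\text{for }|y|\ge1 .
\]
Both claims then follow from the fact that distinct particles are at distance at least one.
\end{proof}

\section{Proof of the density bound}\label{S:density}

\subsection{Two estimates for a single collision}
The first estimate is the only place in this section where the sticking rule enters.

\begin{lemma}\label{L:interference}
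For all $t$ and all $q>0$,
\[
|J_t(q)|\le C\,S_t(q)\;\E\big[1\wedge(q\ell(X_t))^{-\alpha/4}\big].
\]
\end{lemma}

\begin{proof}
Fix $A$ and $B$, and put $\ell=\ell(A)\vee\ell(B)$ and $\psi(l)=1\wedge(ql)^{-\alpha/4}$. Let $\nu$ be the conditional law of $x$ given $O$. Since $\widehat{B^*}(\xi)=e^{-i\xi\cdot x}\hat B(O^{-1}\xi)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
\Big|\int\nu(dx)\oint\hat A(q\theta)\overline{\widehat{B^*}(q\theta)}\,d\theta\Big|^2
\le\oint|\hat A(q\theta)|^2|\hat B(qO^{-1}\theta)|^2d\theta\cdot\oint|\hat\nu(q\theta)|^2d\theta .
\end{equation}
By the decay of the Fourier transform of the sphere, $|\oint e^{iy\cdot\theta}d\theta|\le C|y|^{-1/2}$ for all $y\in\R^d$. Using Definition~\ref{D:spread}(b) for the pairs with $|x-x'|\le u$, we get for every $u>0$
\[
\oint|\hat\nu(q\theta)|^2d\theta=\iint\nu(dx)\nu(dx')\oint e^{iq\theta\cdot(x-x')}d\theta\le\Lambda(u/\ell)^\alpha+C(qu)^{-1/2}.
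\]
The left-hand side is also at most $1$. Taking $u=(\ell/q)^{1/2}$ and recalling that $\alpha\le1/2$, we conclude that it is at most $C\psi(\ell)^2$.

Write $s_A=\oint|\hat A(q\theta)|^2d\theta$, and define $s_B$ likewise. By Definition~\ref{D:spread}(a), the expectation over $O$ of the first factor on the right of \eqref{eq:CS} is at most $\Lambda s_As_B$. Therefore
\[
m_t|J_t(q)|\le C\,\E\big[\sqrt{s_As_B}\,\psi(\ell)\big]\le C\,\E\big[s_A\psi(\ell(B))+s_B\psi(\ell(A))\big].
\]
The clusters $A$ and $B$ are independent, so both terms factorize. This proves the lemma.
\end{proof}

The second estimate uses only positivity. What matters is the power $4$ on the right-hand side, since the density $\rho_t(s)$ itself responds to low frequencies at order $(sq)^2$.

\begin{lemma}\label{L:second}
For all $t$ and all $0<r<s$,
\[
o_t(s)\le4\,o_t(r)+C\int(1\wedge sq)^4e^{-r^2q^2}S_t\,d\omega .
\]
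\end{lemma}

\begin{proof}
For non-negative numbers $a,a',b,b'$ we have
\[
ab'\le(a-2a')_+(b'-2b)_++2ab+2a'b'.
\]
This is clear if $a\le2a'$ or $b'\le2b$, and otherwise it follows by expanding the product. Let $f,g\ge0$ be functions on $\R^d$, and write $\Delta_hf(y)=f(y+h)+f(y-h)-2f(y)$. By positivity,
\[
f(y)-2f(y+h)\le\Delta_hf(y+h),\qquad g(y+h)-2g(y)\le\Delta_hg(y).
\]
Apply the first inequality with $(a,a',b,b')=(f(y),f(y+h),g(y),g(y+h))$ and integrate over $y$. This gives
\begin{equation}\label{eq:shift}
\int f(y)g(y+h)\,dy\le\tfrac12\|\Delta_hf\|_2^2+\tfrac12\|\Delta_hg\|_2^2+4\int fg .
\end{equation}

Take $f=\sum_{z\in A}p_{r/\sqrt2}(\cdot-z)$ and $g=\sum_{z\in B^*}p_{r/\sqrt2}(\cdot-z)$. Average \eqref{eq:shift} over $h$ with the density $p_{\sqrt{s^2-r^2}}$, take expectations and divide by $m_t$. The left-hand side becomes $o_t(s)$ and the last term becomes $4o_t(r)$. By Plancherel's theorem,
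\[
\|\Delta_hf\|_2^2=(2\pi)^{-d}\int(2-2\cos\xi\cdot h)^2e^{-r^2|\xi|^2}|\hat A(\xi)|^2d\xi ,
\]
and similarly for $g$. The average of $(2-2\cos\xi\cdot h)^2$ over $h$ is at most $16(1\wedge s|\xi|)^4$. This bound is radial, so the terms with $f$ and with $g$ are both controlled by $S_t$, as claimed.
\end{proof}

\subsection{Regular scales}
For the rest of this section we fix a final time $T$; no constant will depend on it. Put
\[
\beta=\alpha/8,\qquad\gamma=\beta/2 .
\]

\begin{definition}
A scale $r\ge r_0$ is \emph{regular} if $\rho_T(s)\le(r/s)^\gamma\rho_T(r)$ for all $s\in[r_0,r]$.
\end{definition}

Fix a regular scale $r$, and write
\[
\rho=\rho_T(r),\qquad L_t=(m_t/\rho)^{1/d}.
\]
Thus $L_t$ is the size of a solid body of mass $m_t$ and density $\rho$. By regularity and Lemma~\ref{L:basic}(i)--(ii),
\begin{equation}\label{eq:reg}
\rho_t(s)\le\rho\,\big(1\vee(r/s)^\gamma\big)\qquad\text{for all }t\le T,\ s\ge r_0 .
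\end{equation}
The next lemma says that at wavelengths much shorter than $L_t$ the structure factor is frozen and the colliding clusters hardly overlap.

\begin{lemma}\label{L:freeze}
There is a constant $K_0$ such that the following holds for every $t\le T$ with $L_t\ge r$.
\begin{enumerate}[(i)]
\item $|J_t(q)|\le C(qL_t)^{-\beta}S_t(q)$ for all $q>0$.
\item $S_t(q)\le2S_T(q)$ whenever $qL_t\ge K_0$.
\item $o_t(s)\le C\rho\,(s/L_t)^\beta$ for all $s\ge r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $L=L_t$ and $m=m_t$. Summing over dyadic $s$, we have
\[
(1\vee|y|)^{1-d}\le C\sum_{1\le s\le L}s^{1-d}\mathbf 1_{\{|y|\le s\}}+CL^{1-d}.
\]
For $1\le s\le L$, Lemma~\ref{L:basic}(iii) and \eqref{eq:reg} give $\E\Pi_s(X_t)\le Cm\rho s^d(L/s)^\gamma$. Using \eqref{eq:ell}, \eqref{eq:mass} and $\rho L=mL^{1-d}$, we obtain
\[
\E\big[|X_t|^2\ell(X_t)^{1-d}\big]\le Cm\rho\sum_{1\le s\le L}s(L/s)^\gamma+Cm^2L^{1-d}\le Cm^2L^{1-d}.
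\]
For $\lambda\in(0,1)$, distinguish whether or not $|X_t|\le\lambda^{1/4}m$. By \eqref{eq:mass} and Markov's inequality,
\[
\P(\ell(X_t)\le\lambda L)\le\lambda^{1/4}+C\lambda^{d-3/2}\le C\lambda^{1/4}.
\]
If $qL>1$, take $\lambda=(qL)^{-1/2}$. The expectation in Lemma~\ref{L:interference} is then at most
\[
C(qL)^{-1/8}+(qL)^{-\alpha/8}\le C(qL)^{-\beta}.
\]
If $qL\le1$, use $|J_t|\le S_t$.

(ii) Part (i) applies at every time $v\in[t,T]$. By \eqref{eq:S} and \eqref{eq:tau},
\[
\sup_{v\in[t,T]}|S_v(q)-S_t(q)|\le C(qL_t)^{-\beta}\sup_{v\in[t,T]}S_v(q).
\]
Choose $K_0$ so that $CK_0^{-\beta}\le1/4$. If $qL_t\ge K_0$, the supremum on the right is at most $\frac43S_t(q)$, and hence $S_T(q)\ge\frac23S_t(q)$.

(iii) By Lemma~\ref{L:basic}(iv),
\[
o_t(s)\le\big(o_t(s)-o_t(r_0)\big)+\big(o_t(2r_0)-o_t(r_0)\big)
\le2\int\big(e^{-r_0^2q^2}-e^{-4s^2q^2}\big)|J_t|\,d\omega .
\]
Now use part (i), together with
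\[
\big(e^{-r_0^2q^2}-e^{-4s^2q^2}\big)q^{-\beta}
=2\int_{r_0}^{2s}(uq)^{2-\beta}e^{-u^2q^2}u^\beta\frac{du}u
\le C\int_{r_0}^{2s}e^{-u^2q^2/4}u^\beta\frac{du}u .
\]
This yields
\[
o_t(s)\le C\int_{r_0}^{2s}(u/L_t)^\beta\rho_t(u/2)\frac{du}u .
\]
By Lemma~\ref{L:basic}(ii) and \eqref{eq:reg}, we have $\rho_t(u/2)\le C\rho\,(2s/u)^\gamma$ in this range. Since $\gamma<\beta$, the claim follows.
\end{proof}

We can now show that the density drops after every regular scale.

\begin{proposition}\label{P:drop}
There are constants $K\ge2$ and $\eta\in(0,1)$ such that $\rho_T(Kr)\le(1-\eta)\rho_T(r)$ for every regular scale $r$.
\end{proposition}

\begin{proof}
Let $a\in(0,1/2]$ and $K\ge2$ be parameters, to be chosen at the end. The constants below do not depend on them. Put $s=Kr$ and
\[
\delta=\rho_T(r)-\rho_T(s)=\int\big(e^{-r^2q^2}-e^{-s^2q^2}\big)S_T\,d\omega .
\]
By Lemma~\ref{L:basic}(iii), $L_0\le\sqrt{4\pi}\,r<s/a$. Let $u$ be the first time at which $L_u\ge s/a$, or $u=T$ if that is earlier. Then $L_u\le2s/a$. If $u<T$, then also $L_u\ge s/a$, so that Lemma~\ref{L:freeze} applies at all times in $[u,T)$. If $u=T$, the integrals over $[u,T)$ below vanish. By Lemma~\ref{L:basic}(i),
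\begin{equation}\label{eq:balance}
\delta\ge\rho_u(r)-\rho_u(s)-\int_{[u,T)}o_t(s)\,\tau(dt).
\end{equation}

$\mathbf{1^\circ}$. We first bound the drop at time $u$ from below. By Lemma~\ref{L:freeze}(iii) and \eqref{eq:tau},
\begin{equation}\label{eq:smalloverlap}
\rho-\rho_u(r)=\int_{[u,T)}o_t(r)\,\tau(dt)\le C\rho K^{-\beta}.
\end{equation}
We take $K$ large enough that this is at most $\rho/2$. At the scale $s'=2s/a$, Lemma~\ref{L:basic}(iii) gives
\[
\rho_u(s')\le2(4\pi)^{-d/2}\rho\,(L_u/s')^d\le\rho/4 .
\]
The convexity in Lemma~\ref{L:basic}(ii) now shows that
\begin{equation}\label{eq:gain}
\rho_u(r)-\rho_u(s)\ge\frac{s^2-r^2}{s'^2-r^2}\big(\rho_u(r)-\rho_u(s')\big)\ge\frac{a^2\rho}{32}.
\end{equation}

$\mathbf{2^\circ}$. Consider the times $t\in[u,T)$ with $L_t\ge KL_u$. By Lemma~\ref{L:freeze}(iii) and \eqref{eq:tau}, their contribution to the integral in \eqref{eq:balance} is at most $C\rho K^{-\beta}$.

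$\mathbf{3^\circ}$. The remaining times $t\in[u,T)$ have $\tau$-measure at most $C\log K$. For these we use Lemma~\ref{L:second} and split the integral there at $q=K_0/L_t$. The part with $q<K_0/L_t$ is at most
\[
(K_0s/L_t)^4\rho_t(r)\le C\rho\,(s/L_t)^4 .
\]
For $q\ge K_0/L_t$ we have $S_t\le2S_T$ by Lemma~\ref{L:freeze}(ii). Moreover, since $s\ge2r$,
\[
(1\wedge sq)^4e^{-r^2q^2}\le C\big(e^{-r^2q^2}-e^{-s^2q^2}\big),
\]
so this part is at most $C\delta$. Thus
\[
o_t(s)\le4o_t(r)+C\rho\,(s/L_t)^4+C\delta .
\]
By \eqref{eq:smalloverlap} and \eqref{eq:tau}, these times contribute at most $C\rho K^{-\beta}+C\rho a^4+C\delta\log K$.

$\mathbf{4^\circ}$. Inserting \eqref{eq:gain} and the last two steps in \eqref{eq:balance}, we find
\[
(1+C_1\log K)\,\delta\ge\rho\Big(\frac{a^2}{32}-C_1a^4-C_1K^{-\beta}\Big).
\]
Choose $a$ with $C_1a^2\le1/128$, and then $K$ so large that also $C_1K^{-\beta}\le a^2/128$. The proposition follows with $\eta=a^2/(64+64C_1\log K)$.
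\end{proof}

\subsection{Proof of Theorem~\ref{T:spread}(i)}
Choose $\eps\in(0,\gamma/2]$ so small that $K^{-2\eps}>1-\eta$. By Lemma~\ref{L:basic}(ii)--(iii), the function $s\mapsto s^\eps\rho_T(s)$ attains its maximum over $[r_0,\infty)$ at some point $s_*$. We claim that $s_*<Kr_0$.

Suppose not, and let $r$ maximize $s^\gamma\rho_T(s)$ over $[r_0,s_*/K]$. Then $r$ is regular. Put $z=s_*/r\ge K$. The choice of $s_*$ gives
\[
\rho_T(s_*)\ge z^{-\eps}\rho_T(r).
\]
On the other hand, the choice of $r$ and Proposition~\ref{P:drop} give, respectively,
\[
\rho_T(s_*)\le\rho_T(s_*/K)\le(K/z)^\gamma\rho_T(r),
\qquad
\rho_T(s_*)\le\rho_T(Kr)\le(1-\eta)\rho_T(r).
\]
The first upper bound forces $z^{\gamma-\eps}\le K^\gamma$, so $z\le K^2$. The second then gives $K^{-2\eps}\le1-\eta$, a contradiction.

Consequently, by Lemma~\ref{L:basic}(ii) and (iv),
\[
s^\eps\rho_T(s)\le(Kr_0)^\eps\rho_T(r_0)\le C\qquad\text{for all }s\ge r_0 .
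\]
By Lemma~\ref{L:basic}(iii), $\E\Pi_s(X_T)\le Cm_Ts^{d-\eps}$ for all $s\ge1$. As $T$ was arbitrary, the proof is complete.\qed

\section{Geometry of the aggregates}\label{S:geometry}

\subsection{An upper bound on the diameter}
This subsection uses only part (a) of Definition~\ref{D:spread}; the translation $x$ may be chosen in any way. For a compact set $F$, let $h_F(\theta)=\max_{y\in F}\theta\cdot y$ and $W(F)=\oint h_F\,d\theta$. This is half the mean width of $F$. It is invariant under rigid motions and satisfies $c\diam F\le W(F)\le\diam F$. For a cluster we write $W(A)$ in place of $W(\bar A)$.

\begin{lemma}\label{L:width}
There is $c_0\in(0,1)$ such that, for all clusters $A$ and $B$, we have $W(A\oplus B)\le W(A)+W(B)$ and
\[
\P\Big(W(A\oplus B)\le W(A)+W(B)-c_0\big(W(A)\wedge W(B)\big)\Big)\ge\frac12 .
\]
\end{lemma}

\begin{proof}
Put the origin at a common point of $F=\bar A$ and $G=\overline{B^*}$. Then $h_F,h_G\ge0$ and
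\[
W(A)+W(B)-W(A\oplus B)=\oint h_F\wedge h_G\,d\theta\ge0 .
\]
Before sampling $O$, fix a pair of points realizing the diameter in each of $\bar A$ and $\bar B$. After the collision these pairs are $\{y,y'\}\subset F$ and $\{z,z'\}\subset G$, labelled so that $|y|\ge|y'|$ and $|z|\ge|z'|$. With $a=\diam F$ and $b=\diam G$, we have $a/2\le|y|\le a$ and $b/2\le|z|\le b$.

Let $\phi\in(0,1/10)$. Suppose that there are $v\in F$ and $w\in G$ with $|v|\ge\phi a$ and $|w|\ge\phi b$ such that the angle between $v$ and $-w$ is at least $\phi$. Then
\[
\oint h_F\wedge h_G\,d\theta\ge\oint(\theta\cdot v)_+\wedge(\theta\cdot w)_+\,d\theta\ge c(\phi)\,(a\wedge b),
\]
which is the required gain.

If there are no such $v,w$, then $y$ and $y'$ both lie within $\phi a$ of the line $\R z$. Likewise $z$ and $z'$ both lie within $\phi b$ of the line $\R y$. These two lines make an angle less than $\phi$. Hence the lines spanned by $y-y'$ and by $z-z'$ make an angle at most $2\arcsin(2\phi)+\phi\le6\phi$. This event depends only on $O$. By Definition~\ref{D:spread}(a), it has probability at most $1/2$ if $\phi$ is small enough.
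\end{proof}

\begin{proposition}\label{P:diam}
There are $p\in(1,2)$ and $p'<p$ such that $\E(\diam X_t)^p\le Cm_t^{p'}$ for all $t$.
\end{proposition}

\begin{proof}
Fix $A$ and $B$. Let $w$ be the larger of $W(A)$ and $W(B)$, and let $yw$ be the smaller, with $y\in(0,1]$. By Lemma~\ref{L:width},
\[
\E W(A\oplus B)^p\le w^pg(y),\qquad g(y)=\tfrac12(1+y)^p+\tfrac12\big(1+(1-c_0)y\big)^p .
\]
Put $b=1-c_0/4$. If $p$ is close enough to $1$, then $g'\le p2^{p-1}(1-c_0/2)\le b$ on $[0,1]$, so $g(y)\le1+by$. Let $\kappa=b^{1/(p-1)}$. We have $by\le y^p$ if $y\ge\kappa$, and $by\le\kappa$ otherwise. Therefore
\[
\E W(A\oplus B)^p\le(1+\kappa)\big(W(A)^p+W(B)^p\big).
\]
Lemma~\ref{L:evolution} with $\Phi=W^p$ and Gr\"onwall's inequality now give $\E W(X_t)^p\le Cm_t^{1+2\kappa}$ in both models. As $p\downarrow1$ we have $\kappa=o(p-1)$, so we may choose $p$ with $p'=1+2\kappa<p$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:spread}(ii)}
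Let $\eps_1$ be the exponent obtained in part (i). Write $m=m_t$, and put
\[
r=m^{1/(d-\eps_1/2)},\qquad\zeta=\frac{\eps_1}{2d-\eps_1},
\]
so that $r^{d-\eps_1}=m^{1-\zeta}$. If $R_g(X_t)\le r$, then by Markov's inequality at least half of the ordered pairs of particles are within distance $2r$. That is, $\Pi_{2r}(X_t)\ge|X_t|^2/2$. By \eqref{eq:mass} and part (i),
\[
\P\big(R_g(X_t)\le r\big)\le\P\big(|X_t|\le m^{1-\zeta/3}\big)+\frac{2\,\E\Pi_{2r}(X_t)}{m^{2-2\zeta/3}}\le Cm^{-\zeta/3}.
\]
By Proposition~\ref{P:diam},
\[
\P\big(\diam X_t\ge m^{(p+p')/2p}\big)\le Cm^{-(p-p')/2}.
\]
The exponent of $m$ in $r$ exceeds $1/d$, and $(p+p')/2p<1$. Finally, for every $\eps>0$, \eqref{eq:mass} shows that $m^{1-\eps}\le|X_t|\le m^{1+\eps}$ with probability at least $1-Cm^{-\eps}$. The claim follows on taking $\eps$ small enough.\qed

\subsection{Examples of spread rules}\label{SS:examples}
We now prove Proposition~\ref{P:examples}. For both rules $O$ is uniform, so only Definition~\ref{D:spread}(b) needs to be checked. Condition on $O$ and write $U=U(A,OB)$. This set contains a translate of $\bar A$ and a translate of $-O\bar B$. The arguments below apply equally to either of them, so it suffices to prove the bound with $\ell(A)$ in place of $\ell(A)\vee\ell(B)$. Since probabilities are at most one, a bound with an exponent $\alpha\ge1/2$ implies the bound with $\alpha=1/2$.

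\subsubsection*{Straight trajectories}
Let $\pi_\theta$ be the orthogonal projection onto $\theta^\perp$, and let $\sigma_\theta$ be the $(d-1)$-dimensional volume of $\pi_\theta\bar A$. If $|x-z|\le u$, then the impact parameter lies within distance $u$ of $\pi_\theta z$. Given $\theta$, this has probability at most $Cu^{d-1}/\sigma_\theta$.

Apply the Cauchy--Schwarz inequality to the sum of the indicator functions of the projected particles. This sum is supported on $\pi_\theta\bar A$ and has integral $c|A|$, so
\[
\frac1{\sigma_\theta}\le\frac C{|A|^2}\#\{(y,y')\in A\times A:|\pi_\theta(y-y')|\le1\}.
\]
For uniform $\theta$ and any $v\in\R^d$ we have $\P(|\pi_\theta v|\le1)\le C(1\vee|v|)^{1-d}$. Averaging over $\theta$ and using \eqref{eq:ell}, we obtain
\[
\P\big(|x-z|\le u\bigm|O\big)\le C\big(u/\ell(A)\big)^{d-1}.
\]

\subsubsection*{Brownian trajectories}
Suppose first that $d\ge3$. The law of $x$ is $e_U/\capa U$, where $e_U$ is the equilibrium measure of $U$ for the kernel $|y|^{2-d}$. The potential of $e_U$ is at most one everywhere, so $e_U$ gives mass at most $u^{d-2}$ to any ball of radius $u$. Testing the variational formula for the capacity with the uniform measure on $\bar A$, and using Jensen's inequality,
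\[
\frac1{\capa U}\le\frac1{\capa\bar A}\le\frac C{|A|^2}\sum_{y,y'\in A}\big(1\vee|y-y'|\big)^{2-d}\le C\ell(A)^{2-d}.
\]
This gives the bound with exponent $d-2$.

If $d=2$, we use Beurling's estimate \cite[Chapter III]{GM}: for a planar continuum $U$, the harmonic measure from infinity of a disc of radius $u$ is at most $C(u/\diam U)^{1/2}$. Here $U=\bar A-O\bar B$ is a continuum, and $\diam U\ge1\vee\diam A\ge\ell(A)$. This completes the proof of Proposition~\ref{P:examples}, and with it the proof of Theorem~\ref{T:main}.\qed

\section{Further problems}\label{S:problems}

Our estimates confine $\log|X_t|/\log R_g(X_t)$ to a compact subinterval of $(1,d)$ with high probability, but they do not show that it converges.

\begin{problem}
Does the fractal dimension of ballistic cluster--cluster aggregation exist? Is it the same in the hierarchical and the polydisperse model?
\end{problem}

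In the models treated here, the colliding clusters are independent and the orientation is chosen before the trajectory. Kinetic models weight the pair and the orientation by the collision cross-section, and we have not covered such weights for the ballistic rule. Nor have we verified Definition~\ref{D:spread}(b) for reaction-limited aggregation \cite{JK}, in which all contact positions are equally likely. Proposition~\ref{P:diam} needs no assumption on the translation, which suggests the following question.

\begin{problem}
Does Theorem~\ref{T:spread} hold for every sticking rule in which $O$ is uniform, however the translation $x$ is chosen?
\end{problem}

\end{document}
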